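\documentclass[12pt, a4paper]{amsart}

\usepackage{microtype}
\usepackage[textwidth=400pt, centering]{geometry}
\usepackage{amssymb, mathtools}
\usepackage[colorlinks, citecolor=blue, linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\newcommand{\Kcyc}{K^{\mathrm{cyc}}}
\newcommand{\QQab}{\QQ^{\mathrm{ab}}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\hh}{\hat h}
\newcommand{\LL}{\overline{\mathcal L}}
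\newcommand{\MM}{\overline{\mathcal M}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}

\title[A relative Lehmer-type bound for rational maps]
{A relative Lehmer-type bound for all nonexceptional rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a rational map over a number field $K$ that is not a power,
Chebyshev or Latt\`es map. We show that the points of degree at most
$D$ over the maximal abelian extension of $K$ have canonical height at
least $c/(D^2 \log 2D)$, with $O((D \log 2D)^3)$ exceptions. For
algebraic integers of bounded house, and the degree over the
cyclotomic closure, we obtain the optimal bound $c/D$ with finitely
many exceptions in each degree. Nothing is assumed about the critical
orbits or the reductions of $f$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and let $f \in K(T)$ have degree $d \ge 2$.
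We write $f^n$ for its $n$th iterate and $h$ for the absolute
logarithmic Weil height. The \textit{canonical height} of
$\alpha \in \PP^1(\Kbar)$ is
\[
  \hh_f(\alpha) = \lim_{n \to \infty} \frac{h(f^n(\alpha))}{d^n}.
\]
It vanishes if $\alpha$ is \textit{preperiodic}, that is, has finite
orbit. Otherwise it is positive and $\alpha$ is called
\textit{wandering}. We say that $f$ is \textit{exceptional} if it is
conjugate over $\Kbar$ to $T^{\pm d}$, to plus or minus a Chebyshev
polynomial, or to a Latt\`es map.

Our main result bounds $\hh_f$ from below in terms of the degree over
the maximal abelian extension $\Kab$ of $K$.

\begin{thm}\label{thm:main}
Let $f \in K(T)$ be nonexceptional. There exist $c, C > 0$, depending
only on $K$ and $f$, such that for all
$D \in \NN = \{1, 2, \dots\}$ the set
\begin{equation}\label{eqn:set}
  \left\{ \alpha \in \PP^1(\Kbar) \colon
  [\Kab(\alpha) : \Kab] \le D, \
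  \hh_f(\alpha) \le \frac{c}{D^2 \log 2D} \right\}
\end{equation}
has at most $C (D \log 2D)^3$ elements.
\end{thm}

Northcott's theorem fails over $\Kab$, so the finiteness
of~\eqref{eqn:set} is part of the assertion. Note that the set
contains every preperiodic point of degree at most $D$ over $\Kab$.

Over the cyclotomic closure $\Kcyc = K\QQab$ we reach the optimal
decay for algebraic integers of bounded \textit{house}, the house
being the largest absolute value of a complex conjugate.

\begin{thm}\label{thm:house}
Let $f \in K(T)$ be nonexceptional. There exists $c = c(K, f) > 0$
with the following property. For all $D \in \NN$ and $B \ge 1$, all
but finitely many algebraic integers $\alpha$ of house at most $B$
with $[\Kcyc(\alpha) : \Kcyc] \le D$ satisfy
\[
  \hh_f(\alpha) \ge \frac{c}{D}.
\]
\end{thm}

To see that $1/D$ cannot be improved, let $f$ be a monic polynomial
over the ring of integers $O_K$. As $\zeta$ runs over the roots of
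unity, the roots of $f^n(T) - \zeta$ are infinitely many algebraic
integers of bounded house. They have degree at most $d^n$ over $\Kcyc$
and canonical height $O(d^{-n})$.

\subsection{Context}

The Dynamical Lehmer Conjecture~\cite[Conjecture~3.25]{Sil07} asks for
$\hh_f(\alpha) \gg [K(\alpha) : K]^{-1}$ on wandering points. Its
relative form replaces $K$ by $\Kab$. For $f = T^2$, Amoroso and
Zannier~\cite{AZ00} proved the relative form up to a power of the
logarithm, following Amoroso and Dvornicich~\cite{AD00}.

If $f \in O_K[T]$ and $\alpha$ is an algebraic integer, then
$\hh_f(\alpha)$ is the mean of the local heights
$\hat\lambda_{\sigma(f)}(\sigma(\alpha))$ over the embeddings
$\sigma \colon K(\alpha) \to \CC$. Here
$\hat\lambda_f = \lim d^{-n} \log^+ |f^n|$. Taking a maximum in place
of the mean gives the dynamical Schinzel--Zassenhaus problem.
Dimitrov~\cite{Dim} solved it for $T^2$.
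Habegger--Schmidt~\cite{HS24, HS26} and Hao~\cite{Hao26} treated
classes of postcritically bounded polynomials of prime power degree.
Cangini~\cite[Conjecture~6.1]{Can26b} formulated a version relative
to $\QQab$ and proved it for $T^2 - 1$. For this polynomial he deduced
that $\hh_f(\alpha) \gg [\QQab(\alpha) : \QQab]^{-2}$ for wandering
algebraic integers. In the absolute setting, Mello~\cite{Mel26} proved
that $\hh_f(\alpha) \gg_\varepsilon [K(\alpha) : K]^{-1-\varepsilon}$
for wandering $\alpha$ whenever
\begin{equation}\label{eqn:shape}
  f \in O_K[T] \text{ is monic}, \quad d = p^e, \quad
  f \equiv T^d + f(0) \bmod p
\end{equation}
for some prime $p$. All these results use that $f$ essentially lifts
a Frobenius map.

Much less is known for a general map. Baker~\cite{Bak06} showed that
a number field of degree $D$ contains $O(D \log 2D)$ points of
canonical height at most $c/D$. After work of Looper~\cite{Loo21} and
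Cangini~\cite{Can26a} on special classes, Ferraguti and
Pagano~\cite{FP26} proved that $\Kab$ contains only finitely many
points of sufficiently small canonical height. This is the case
$D = 1$ of Theorem~\ref{thm:main}; their theorem also covers Latt\`es
maps without complex multiplication. They, and independently
Ji--Song--Xie~\cite{JSX26}, settled the Andrews--Petsche
conjecture~\cite{AP20} on abelian backward orbits. We know of no
earlier bound for a general $f$ that is quantitative in the degree
over $\Kab$.

\subsection{Motivation}

The first purpose of Theorem~\ref{thm:main} is to carry lower bounds
from $K$ to $\Kab$. The resulting statements have no exceptions.

\begin{corollary}\label{cor:transfer}
Let $f \in K(T)$ be nonexceptional. For a wandering point $\alpha$
write $D = [\Kab(\alpha) : \Kab]$.
\begin{itemize}
\item[(i.)] We have $\hh_f(\alpha) \ge \exp(-C D^2 (\log 2D)^3)$ with
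$C = C(K, f)$.
\item[(ii.)] Let $\kappa \ge 1$. If
$\hh_f(\alpha) \gg [K(\alpha) : K]^{-\kappa}$ for all wandering
$\alpha$, then $\hh_f(\alpha) \gg (D \log 2D)^{-3\kappa}$ for all
wandering $\alpha$.
\item[(iii.)] If $f$ satisfies~\eqref{eqn:shape}, then
$\hh_f(\alpha) \gg_\varepsilon D^{-3-\varepsilon}$ for all
$\varepsilon > 0$. This applies to $T^2 + b$ for every
$b \in O_K \setminus \{0, -2\}$.
\end{itemize}
\end{corollary}

So a nonexceptional map admits a lower bound of polynomial decay over
$\Kab$ if and only if it admits one over $K$.

Second, the theorem measures how far backward orbits and periodic
points are from being abelian.

\begin{corollary}\label{cor:AP}
Let $f \in K(T)$ be nonexceptional and let
$\alpha_0 \in \PP^1(\Kbar)$. All but $O(d^n/n^3)$ of the points
$\alpha$ with $f^n(\alpha) = \alpha_0$ or $f^n(\alpha) = \alpha$ have
degree greater than $d^{n/3}/n^2$ over $\Kab$.
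\end{corollary}

Third, the left-hand side of Cangini's conjecture is at least
$\hh_f(\alpha)$. Hence Theorem~\ref{thm:house} proves that conjecture
for every nonexceptional polynomial and for integers of bounded house,
up to finitely many exceptions in each degree. For the maximum over
all conjugates, no hypothesis on the house is needed.

\begin{corollary}\label{cor:SZ}
Let $f \in O_K[T]$ be nonexceptional. There exists $c = c(K, f) > 0$
such that, for each $D \in \NN$, all but finitely many algebraic
integers $\alpha$ with $[\QQab(\alpha) : \QQab] \le D$ satisfy
\[
  \max_{\sigma \colon K(\alpha) \to \CC}
  \hat\lambda_{\sigma(f)}(\sigma(\alpha)) \ge \frac{c}{D}.
\]
\end{corollary}

We do not prove any of the above conjectures in full; see
Section~\ref{sec:final}.

\subsection{Method}

Let $A$ be the minimal polynomial of $\alpha$ over $\Kab$. As
in~\cite{AD00, AZ00}, we apply to $A$ a Frobenius or an inertia
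element $\sigma$ at a fixed prime $p$. As in~\cite{FP26}, we then work
in $\PP^1 \times \PP^1$. Our points are the pairs $(\alpha, \beta)$
with $\sigma A(\beta) = 0$. For $D = 1$, all conjugates of the pair
reduce to the graph of Frobenius or to the diagonal. In general, we
only know this for a proportion $1/D$ of the pairs. An auxiliary
construction shows that this proportion still forces many pairs onto
a curve of degree $O(D^2 \log 2D)$.

We therefore need the dynamical Bogomolov theorem of
Ghioca--Nguyen--Ye~\cite{GNY19} with control in the degree of the
curve. This is Theorem~\ref{thm:gap}: the height of a nonfibral curve
is either zero or bounded below by a constant independent of the
curve. Like~\cite{GNY19}, we rely on Levin's theorem on symmetries of
Julia sets. We apply it after magnifying each coordinate by an iterate
of $f$, to the scale at which most sheets of the curve are unbranched.
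The arithmetic Hodge index theorem shows that many sheets of a curve
of small height are then close to symmetries.

Curves of positive height contain few small points. For curves of
height zero, Theorem~\ref{thm:gap} gives a finiteness statement in the
spirit of Pakovich~\cite{Pak23}. It lets us choose $p$ so that the
congruence is nontrivial on all of them at once, a step modeled
on~\cite{FP26}. Theorem~\ref{thm:house} combines
Theorem~\ref{thm:gap} with Loxton's theorem, which Dvornicich and
Zannier~\cite{DZ07} brought into dynamics.

\subsection*{Outline}

Section~\ref{sec:forms} introduces the norms of forms and the heights
of curves. Section~\ref{sec:congruences} contains the congruences and
the auxiliary construction. The external results are stated in
Section~\ref{sec:background}, and the theorems and corollaries are
proved in Section~\ref{sec:proof}.

\section{Properties of forms and of the height of a curve}
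\label{sec:forms}

Both theorems for $K$ follow from the theorems for $K(\sqrt{-1})$, so
we assume that $\sqrt{-1} \in K$. Constants, including those implied
by $\ll$ and $O(\cdot)$, depend only on $K$ and $f$ unless we say
otherwise. \textit{Conjugate} means conjugate over $K$.

For each place $v$ of $K$, let $|\cdot|_v$ extend the usual absolute
value on $\QQ$. Put $n_v = [K_v : \QQ_v]/[K : \QQ]$ and fix an
embedding $\Kbar \to \CC_v$. If $z$ is a $\Kbar$-point and $\varphi$
is a function on $\CC_v$-points, then $\langle \varphi \rangle_z$
denotes the mean of $\varphi$ over the conjugates of $z$. We single
out one archimedean place, denoted by $\infty$, and use it to regard
$\Kbar$ as a subfield of $\CC$.

\subsection{Forms}

Choose a homogeneous lift $\bff$ of $f$ over $K$, with iterates
$\bff^j = (f_{j,0}, f_{j,1})$. For $\bx \in \CC_v^2 \setminus \{0\}$,
let $|\bx|_v$ be the maximum norm and set
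\[
  G_v(\bx) = \lim_{j \to \infty} d^{-j} \log |\bff^j(\bx)|_v.
\]
Then $G_v \circ \bff = d G_v$ and
$|G_v(\bx) - \log |\bx|_v| \le c_v$ for some $c_v \ge 0$. We call a
finite place $v$ \textit{good} if $\bff$ is $v$-integral with unit
resultant. Almost all places are good, and at those we take $c_v = 0$.
See~\cite[Chapter~5]{Sil07}.

Let $n \in \{1, 2\}$. For $z \in (\PP^1)^n(\Kbar)$, let $\hh_f(z)$ be
the sum of the canonical heights of the coordinates. A \textit{form}
on $(\PP^1)^n$ is a multihomogeneous polynomial
$F(\bx_1, \dots, \bx_n)$. If $F$ has degrees $r_1, \dots, r_n$, then
\[
  \|F\|_v = |F(\bx_1, \dots, \bx_n)|_v
  \exp\Bigl( - \sum_i r_i G_v(\bx_i) \Bigr)
\]
is a function on $(\PP^1)^n(\CC_v)$. We say that $F$ has
\textit{degree $r$} if all $r_i$ equal $r$. If such an $F$ is defined
over $K$ and $F(z) \neq 0$, the product formula reads
\begin{equation}\label{eqn:product}
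  \sum_v n_v \langle \log \|F\|_v \rangle_z = - r \hh_f(z).
\end{equation}

We call $r$ \textit{admissible} if $r = d^s - 1$ with $s \in \NN$.
Every interval $[R, 2dR]$ with $R \ge 1$ contains an admissible
integer. The next lemma uses a basis of the kind introduced by Baker
and Rumely~\cite{BR06}.

\begin{lemma}\label{lemma:basis}
Let $r$ be admissible. The forms of degree $r$ on $(\PP^1)^n$ have a
basis $\mathcal B_r$ over $K$, integral at all good places, with the
following property. There are $\kappa_v \ge 0$ with
$\sum_v n_v \kappa_v \ll \log 2r$ such that
\[
  \log \Bigl\| \sum_{e \in \mathcal B_r} u_e e \Bigr\|_v
  \le \log \max_e |u_e|_v + \kappa_v
\]
for all $v$ and all $u_e \in \CC_v$. In particular, the vector
$(e(z))_{e \in \mathcal B_r}$ has projective height at most
$r \hh_f(z) + O(\log 2r)$.
\end{lemma}

\begin{proof}
For $n = 1$ we take the $d^s$ forms
\[
  \prod_{j = 0}^{s - 1} f_{j,0}^{\,i_j} f_{j,1}^{\,d - 1 - i_j},
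  \qquad 0 \le i_j \le d - 1,
\]
all of degree $r$. Up to a common factor they are the functions
$\prod_j f^j(T)^{i_j}$. These form a basis of $K(T)$ over $K(f^s(T))$,
so our forms are linearly independent. For $n = 2$ we take products of
two such forms. Since $\log |\bff^j(\bx)|_v \le d^j G_v(\bx) + c_v$,
we may choose $\kappa_v = n s (d - 1) c_v$ at the finite places and
add $n \log (r + 1)$ at the archimedean ones.
\end{proof}

\subsection{The height of a curve}

We use the intersection theory of adelic line
bundles~\cite{Zha95}, with arithmetic intersection numbers divided by
the degree over $\QQ$ of the base field. The $G_v$ define a
semipositive adelic metric on $\mathcal O(1)$. The resulting nef
bundle $\LL_f$ has height function $\hh_f$ and satisfies
$f^* \LL_f = d \LL_f$ and $\LL_f^2 = 0$. Its curvature at $\infty$ is
the equilibrium measure $\mu_f$ on $\PP^1(\CC)$. This probability
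measure has continuous potentials, has no atoms, and its support is
the Julia set $J_f$.

Let $g$ be either $f$ or $T^d$. Let
$X \subset \PP^1 \times \PP^1$ be an irreducible curve over $\Kbar$
with normalization $\widetilde X$. Denote the projections by
$x, y \colon \widetilde X \to \PP^1$ and their degrees by $a(X)$ and
$b(X)$. We call $X$ \textit{fibral} if $a(X) b(X) = 0$. Define
\[
  \deg X = a(X) + b(X), \qquad
  \hh_{g,f}(X) = x^* \LL_g \cdot y^* \LL_f \ge 0.
\]
Both quantities are invariant under conjugation, and we extend them
additively to divisors. We abbreviate $\hh = \hh_{f,f}$. If
$(g^k, f^l)$ maps $X$ onto $X'$ with degree $e$, the projection formula
gives
\begin{equation}\label{eqn:projection}
\begin{gathered}
  e\, a(X') = d^k a(X), \qquad e\, b(X') = d^l b(X), \\
  e\, \hh_{g,f}(X') = d^{k + l} \hh_{g,f}(X).
\end{gathered}
\end{equation}

\begin{lemma}\label{lemma:divisor}
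Let $F = \sum_{e \in \mathcal B_r} u_e e$ be a nonzero form over $K$
on $\PP^1 \times \PP^1$. Then $\hh(\dv F) \le h(u) + O(\log 2r)$,
where $h(u)$ is the projective height of $(u_e)_e$.
\end{lemma}

\begin{proof}
Let $\LL_1, \LL_2$ be the pullbacks of $\LL_f$ to
$\PP^1 \times \PP^1$. Pulling back by $(f, \mathrm{id})$ gives
$d^2 \LL_1^2 \LL_2 = d \LL_1^2 \LL_2$. So this number vanishes, and
likewise $\LL_1 \LL_2^2 = 0$. Now compute
$r(\LL_1 + \LL_2) \LL_1 \LL_2 = 0$ with the section $F$, by the
induction formula~\cite{CT09}. This yields
\[
  \hh(\dv F) = \sum_v n_v \int \log \|F\|_v \,
  c_1(\LL_1)_v \, c_1(\LL_2)_v.
\]
The integrals are taken against probability measures, so
Lemma~\ref{lemma:basis} gives the bound.
\end{proof}

\section{Congruence conditions and the auxiliary form}
\label{sec:congruences}

In this section $p$ is a prime that splits completely in $K$, and
$\p$ is a good place above it. Thus $K_\p = \QQ_p$ and
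$n_\p = 1/[K : \QQ]$. Constants may depend on $p$, which will later be
fixed in terms of $K$ and $f$.

A form over $\CC_p$, or a vector in $\CC_p^2$, is \textit{primitive}
if the largest absolute value of its coefficients is $1$. For a
primitive form $P$ we have $\|P\|_\p \le 1$. We define the
\textit{proximity} to $P$ by
\[
  \rho_P = \min \left\{ 1, - \frac{\log \|P\|_\p}{\log p} \right\}
  \in [0, 1].
\]

\subsection{Congruences}

Let $L/K$ be a finite abelian extension and let $L_\p$ be the closure
of $L$ in $\CC_p$. Following~\cite{AD00, AZ00}, we fix an element
$\sigma_L \in \Gal(L_\p/\QQ_p) \subseteq \Gal(L/K)$.

If $\p$ is unramified in $L$, then $\sigma_L$ is the Frobenius. For all
$u \in L_\p$ with $|u|_\p \le 1$ we have
\begin{equation}\label{eqn:frob}
  |\sigma_L(u) - u^p|_\p \le p^{-1}.
\end{equation}

Suppose that $\p$ ramifies in $L$. By the local Kronecker--Weber
theorem, $L_\p \subseteq \QQ_p(\zeta)$ for a root of unity $\zeta$,
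which we take of minimal order. This order is divisible by $p$, so
$L_\p \not\subseteq \QQ_p(\zeta^p)$. Let $\sigma_L \neq 1$ be the
restriction of an element of $\Gal(\QQ_p(\zeta)/\QQ_p(\zeta^p))$. That
element multiplies $\zeta$ by a $p$th root of unity, and the ring of
integers of $\QQ_p(\zeta)$ is $\ZZ_p[\zeta]$. So for all $u \in L_\p$
with $|u|_\p \le 1$ we have
\begin{equation}\label{eqn:inertia}
  |\sigma_L(u) - u|_\p \le p^{-1/(p - 1)}.
\end{equation}

Let $\alpha \in \Kbar$. Let $A$ be its monic minimal polynomial over
$\Kab$, and let $L$ be generated over $K$ by the coefficients of $A$.
We define $\Pi(\alpha)$ to be the set of roots of $\sigma_L A$. We say
that $\alpha$ has \textit{type $1$} if $\p$ is unramified in $L$, and
\textit{type $2$} otherwise. Conjugate points have the same field $L$,
and hence the same type. Write $\bx \wedge \by = x_0 y_1 - x_1 y_0$
and $\bx^{(p)} = (x_0^p, x_1^p)$, and set
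\[
  H_1 = \bx^{(p)} \wedge \by, \qquad H_2 = (\bx \wedge \by)^{p - 1}.
\]

\begin{prop}\label{prop:congruence}
Let $\alpha \in \Kbar$ have type $i$.
\begin{itemize}
\item[(i.)] The set $\Pi(\alpha)$ consists of
$[\Kab(\alpha) : \Kab]$ conjugates of $\alpha$, and
$\Pi(\tau \alpha) = \tau \Pi(\alpha)$ for all
$\tau \in \Gal(\Kbar/K)$.
\item[(ii.)] If $i = 2$, then $\alpha \notin \Pi(\alpha)$.
\item[(iii.)] We have
$\sum_{\beta \in \Pi(\alpha)} \rho_{H_i}(\alpha, \beta) \ge 1$.
\end{itemize}
\end{prop}

\begin{proof}
Write $\sigma = \sigma_L$. The polynomial $\sigma A$ divides the
minimal polynomial of $\alpha$ over $K$. Moreover
$\sigma \tau A = \tau \sigma A$, because $L/K$ is abelian. This
gives~(i.). If $i = 2$, then $\sigma \neq 1$ on $L$. So $A$ and
$\sigma A$ are distinct monic irreducible polynomials over $\Kab$,
which gives~(ii.).

For (iii.), homogenize $A$ and divide it by a coefficient of largest
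absolute value at $\p$. The resulting form $A^*$ is primitive, and so
is $\sigma A^*$. By Gauss's lemma,
\[
  |\sigma A^*(\by)|_\p
  = \prod_{\beta \in \Pi(\alpha)} |\by \wedge \by_\beta|_\p,
\]
where $\by_\beta$ is a primitive vector representing $\beta$. Let
$\bx$ be a primitive vector representing $\alpha$, so that
$A^*(\bx) = 0$. If $i = 1$, then~\eqref{eqn:frob} gives
$\sigma A^*(\bx^{(p)}) \equiv A^*(\bx)^p = 0$ modulo $p$. If $i = 2$,
then~\eqref{eqn:inertia} gives
$|\sigma A^*(\bx)|_\p^{p - 1} \le p^{-1}$. In both cases
$\prod_\beta \|H_i\|_\p(\alpha, \beta) \le p^{-1}$. We conclude since
$t \mapsto \min\{1, t\}$ is subadditive on $[0, \infty]$.
\end{proof}

\subsection{The auxiliary form}

We now show that small points with a noticeable mean proximity lie on
a hypersurface of controlled degree.

\begin{prop}\label{prop:auxiliary}
There exists $c_1 > 0$ with the following property. Let
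$n \in \{1, 2\}$ and $R, w \ge 1$. Let $P$ be a primitive form over
$\ZZ_p$ on $(\PP^1)^n$ whose degrees are at most $R$. Then there is a
nonzero form $F$ over $K$, of degree $r \ll R w^2 \log (2Rw)$, that
vanishes at every $z \in (\PP^1)^n(\Kbar)$ with
\[
  \hh_f(z) \le \frac{c_1}{R w^2}
  \quad \text{and} \quad
  \langle \rho_P \rangle_z \ge \frac{1}{w}.
\]
\end{prop}

\begin{proof}
Let $\Lambda \ge 2$ be a constant to be chosen, and put
$N = \lceil \Lambda w \log (2Rw) \rceil$. Take an admissible $r$ with
\[
  4 R w N / n_\p \le r \le 8 d R w N / n_\p.
\]
Let $V$ be the $\ZZ_p$-module of forms of degree $r$, and let $V_N$ be
the submodule of multiples of $P^N$. By Gauss's lemma $V/V_N$ is free,
and its rank is at most $n R N (r + 1)^{n - 1}$. Therefore
\[
  [V : p^N V + V_N] \le Q^{(r + 1)^n}, \qquad
  \text{where } Q = p^{2 R N^2 / r}.
\]
The set $\mathcal B_r \subset V$ has $(r + 1)^n$ elements. By the
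pigeonhole principle, $p^N V + V_N$ contains a nonzero
$F = \sum_{e \in \mathcal B_r} u_e e$ with $u_e \in \ZZ$ and
$|u_e| \le Q$. It satisfies
\[
  \|F\|_\p \le \max\{p^{-N}, \|P\|_\p^N\} = p^{-N \rho_P}.
\]

Let $z$ be as in the statement and suppose that $F(z) \neq 0$. Put
$\theta = n_\p N (\log p)/w$. Insert the last inequality
in~\eqref{eqn:product}, and use Lemma~\ref{lemma:basis} at the other
places. We obtain
\[
  \theta \le \log Q + r \hh_f(z) + O(\log 2r).
\]
The lower bound for $r$ gives $\log Q \le \theta/2$. The upper bound
gives $r \hh_f(z) \le \theta/4$ if we take
$c_1 = n_\p^2 (\log p)/(32 d)$. Hence
\[
  \Lambda \log (2Rw) \ll \theta \ll \log 2r
  \ll \log \Lambda + \log (2Rw),
\]
with implied constants independent of $\Lambda$. This is false once
$\Lambda$ is large enough.
\end{proof}

\section{Levin's theorem and tools from Diophantine geometry}
\label{sec:background}

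We state the external results in the form in which we apply them. The
first is Levin's finiteness theorem for symmetries of a Julia
set~\cite{Lev90}; see also~\cite{GNY19}. It is the only place where
we use that $f$ is nonexceptional.

\begin{thm}[Levin]\label{thm:levin}
Let $f$ be nonexceptional and let $U$ be a disk centered at a point of
$J_f$. Let $\gamma_j \colon U \to \PP^1(\CC)$, for $j \in \NN$, be
pairwise distinct holomorphic maps such that each $\gamma_j^* \mu_f$
is a positive multiple of $\mu_f|_U$. Then $(\gamma_j)$ does not
converge locally uniformly to a nonconstant map.
\end{thm}

A sequence of points of a variety is \textit{generic} if each proper
Zariski closed subset contains only finitely many of its terms.

\begin{thm}\label{thm:arakelov}
Let $Y$ be a smooth, projective, geometrically irreducible variety
over a number field, and let $\MM$ be an integrable adelic line bundle
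on $Y$.
\begin{itemize}
\item[(i.)] \emph{(Faltings--Hriljac; see~\cite{YZ17}.)} If $Y$ is a
curve and $\deg \mathcal M = 0$, then $\MM^2 \le 0$.
\item[(ii.)] \emph{(Zhang~\cite[Theorem~1.10]{Zha95}.)} Let $Y$ be a
curve, and let $\MM$ be ample and semipositive with nonnegative height
function. Let $\lambda$ be the infimum of all $t$ such that infinitely
many points have height at most $t$. Then
\[
  \frac{\MM^2}{2 \deg \mathcal M} \le \lambda
  \le \frac{\MM^2}{\deg \mathcal M}.
\]
\item[(iii.)] \emph{(Yuan~\cite[Theorem~3.1]{Yua08}.)} Let $\MM$ be
ample and semipositive with $\MM^{\dim Y + 1} = 0$. Consider a generic
sequence whose heights tend to $0$. At each place $v$, its Galois
orbits equidistribute on the analytification of $Y$ to the probability
measure proportional to $c_1(\MM)_v^{\dim Y}$.
\end{itemize}
\end{thm}

The next statement follows from the Bombieri--Vaaler form of Siegel's
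lemma, together with duality and Hadamard's inequality for the height
of a subspace; see~\cite[Sections~2.8 and~2.9]{BG06}.

\begin{thm}[Bombieri--Vaaler]\label{thm:siegel}
Let $W \subseteq K^N$ be a subspace of dimension at least $N/2$.
Suppose that $W \otimes \Kbar$ is cut out by linear forms over $\Kbar$
of projective height at most $\theta \ge 0$. Then $W$ contains a
nonzero vector of projective height at most
$\theta + \frac12 \log N + O_K(1)$.
\end{thm}

Finally, we need the extension of Loxton's theorem~\cite{Lox72} to
number fields~\cite[Theorem~L]{DZ07}.

\begin{thm}[Loxton, Dvornicich--Zannier]\label{thm:loxton}
For each $B \ge 1$ there exist $s \in \NN$ and a finite set
$E \subset K$ with the following property. Every algebraic integer in
$\Kcyc$ of house at most $B$ is a sum of at most $s$ terms $u \zeta$,
where $u \in E$ and $\zeta$ is a root of unity.
\end{thm}

\section{Proof of Theorems~\ref*{thm:main} and~\ref*{thm:house}}
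\label{sec:proof}

From now on $f$ is nonexceptional. Let $g \in \{f, T^d\}$. Fix an open
disk $U \subset \CC$ that is centered at a point of $J_g$ and contains
no critical value of $g^4$.

Let $\omega$ be the Fubini--Study form of mass $1$. Let $\mathcal N$
be the set of holomorphic maps $\gamma \colon U \to \PP^1(\CC)$ with
$\int_U \gamma^* \omega \le 1/2$. A nonconstant meromorphic function
on $\CC$ has area at least $1$, so $\mathcal N$ is normal by Zalcman's
lemma. It is also closed, hence compact for locally uniform
convergence.

We normalize $dd^c$ by $dd^c \log |z| = \delta_0$, and write
$I(\varphi) = \int d\varphi \wedge d^c \varphi$ for the Dirichlet
energy. For $\gamma \in \mathcal N$ define
\[
  \mathcal E(\gamma) = \min_{8 \le t \le 8d} \ \sup_{\varphi}
  \left( 2 \int_U \varphi \, (\mu_g - t \gamma^* \mu_f)
  - I(\varphi) \right) \in [0, \infty],
\]
where $\varphi$ runs over the smooth real functions with compact
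support in $U$. Since $\mu_f$ has continuous potentials, the
expression in parentheses is continuous in $(\gamma, t)$. So the
minimum is attained and $\mathcal E$ is lower semicontinuous. Scaling
$\varphi$ shows that $\mathcal E(\gamma) = 0$ if and only if
$\mu_g|_U = t \gamma^* \mu_f$ for some $t \in [8, 8d]$. In that case
$\gamma$ is nonconstant, because $\mu_g(U) > 0$.

The count of inverse branches in the next lemma follows a classical
argument; compare~\cite{Lyu83}.

\begin{lemma}\label{lemma:branches}
There exists $C_0 > 0$ with the following property. Let $X$ be a
nonfibral irreducible curve. Let $S$ be the disjoint union of the
compact Riemann surfaces that normalize the conjugates of $X$. Then
there are $k, l \ge 0$ with $d^l \le 2d\, a(X)$ such that the maps
\[
  \xi = g^k \circ x, \quad \eta = f^l \circ y
  \colon S \longrightarrow \PP^1(\CC)
\]
satisfy the following. There are at least $(\deg \xi)/8$ inverse
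branches $\psi \colon U \to S$ of $\xi$, with disjoint images, for
which
\[
  \eta \circ \psi \in \mathcal N \quad \text{and} \quad
  \mathcal E(\eta \circ \psi) \le C_0 \hh_{g,f}(X).
\]
\end{lemma}

\begin{proof}
Write $a = a(X)$ and $b = b(X)$, and let $q$ be the number of
conjugates of $X$. Choose first $k$ and then $l$ so that $m_1 = d^k a$
and $m_2 = d^l b$ satisfy
\[
  16 a b \le m_1 \le 16 d a b, \qquad t = m_1/m_2 \in [8, 8d].
\]
This is possible since $b \le m_1/8$. We have $d^l \le 2da$ and
$\deg \xi = q m_1$.

Consider one component of $S$. Its genus is at most $(a - 1)(b - 1)$.
By Riemann--Hurwitz, the ramification divisor $R_x$ of $x$ has degree
at most $2ab \le m_1/8$. The ramification divisor of $\xi$ is
\[
  R_x + \sum_{j = 0}^{k - 1} (g^j \circ x)^* R_g.
\]
The $j$th summand lies above the image under $g^{k - j}$ of the
critical set of $g$. So only the terms with $j \le k - 5$ can meet
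$\xi^{-1}(U)$, and their total degree is at most
$2 a d^{k - 4} \le m_1/8$. Thus the ramification of $\xi$ above $U$ has
degree at most $m_1/4$. A component of $\xi^{-1}(U)$ of degree
$e \ge 2$ carries ramification of degree at least $e - 1 \ge e/2$.
Hence at least $m_1/2$ components have degree $1$, and each defines an
inverse branch $\psi$.

The areas of the corresponding maps $\eta \circ \psi$ add up to at
most $m_2 \le m_1/8$. So at most $m_1/4$ of these maps lie outside
$\mathcal N$. Over all components of $S$, we obtain a set $\Psi$ of at
least $q m_1/4$ branches with $\eta \circ \psi \in \mathcal N$.

On $\widetilde X$, over the field of definition of $X$, consider the
adelic $\QQ$-line bundle
\[
  \MM = d^k x^* \LL_g - t d^l y^* \LL_f.
\]
It has degree $0$, and
\[
  \MM^2 = - \frac{2 m_1^2}{ab} \hh_{g,f}(X)
  \ge - 32 d m_1 \hh_{g,f}(X).
\]
The field of definition has $q$ places above $\infty$, each of weight
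$n_\infty/q$. They correspond to the components of $S$, where $\MM$
has curvature $\xi^* \mu_g - t \eta^* \mu_f$. Multiply the metrics at
these places by $e^{-\varphi}$, with $\varphi$ a smooth real function
on $S$. Theorem~\ref{thm:arakelov}.(i.) applied to the new bundle
gives
\[
  \MM^2 + \frac{n_\infty}{q} \left(
  2 \int_S \varphi \, (\xi^* \mu_g - t \eta^* \mu_f) - I(\varphi)
  \right) \le 0.
\]
We may choose $\varphi$ independently on each of the disjoint disks
$\psi(U)$, with compact support there. As $I$ is conformally
invariant, it follows that
\[
  \sum_{\psi \in \Psi} \mathcal E(\eta \circ \psi)
  \le \frac{32 d}{n_\infty} \, q m_1 \hh_{g,f}(X).
\]
Put $C_0 = 256 d/n_\infty$. Then at most $q m_1/8$ summands exceed
$C_0 \hh_{g,f}(X)$, and the remaining branches are as required.
\end{proof}

The main technical theorem is the following gap for the height of a
curve. The constant depends neither on the degree of the curve nor on
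its field of definition.

\begin{thm}\label{thm:gap}
There exist $c_0 > 0$ and a reduced divisor $Z$ on
$\PP^1 \times \PP^1$, defined over $K$ and without fibral components,
such that the following statements hold for every nonfibral
irreducible curve $X$.
\begin{itemize}
\item[(i.)] We have $\hh_{T^d, f}(X) \ge c_0$.
\item[(ii.)] If $\hh(X) < c_0$, then $\hh(X) = 0$ and
$(f^k, f^l)(X) \subseteq Z$ for some $k, l \ge 0$.
\end{itemize}
\end{thm}

\begin{proof}
For (i.) let $g = T^d$, so that $\mu_g$ is the Haar measure of the
unit circle. Suppose that $\mathcal E(\gamma) = 0$ for some
$\gamma \in \mathcal N$. Pick a point $z_0 \in U$ on the circle at
which $\gamma$ is finite and unramified. Then $\gamma(z_0) \in J_f$.
For small real $\vartheta$, the maps
$z \mapsto \gamma(e^{i \vartheta} \gamma^{-1}(z))$ are defined on a
fixed disk around $\gamma(z_0)$ and preserve $\mu_f$. They are
pairwise distinct and tend to the identity as $\vartheta \to 0$. This
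contradicts Theorem~\ref{thm:levin}. So $\mathcal E$ has a positive
lower bound on the compact set $\mathcal N$, and
Lemma~\ref{lemma:branches} gives~(i.).

For (ii.) let $g = f$ and write $\mu = \mu_f$. For a nonfibral
irreducible curve $X'$, push the probability measure $x^* \mu/a(X')$
forward to $\PP^1(\CC)^2$. Let $\nu_{X'}$ be the mean of these
measures over the conjugates of $X'$.

\textsc{Step 1}: A test function. The zero set of $\mathcal E$ is
compact and consists of nonconstant maps. By Theorem~\ref{thm:levin}
it is finite. Let $U' \subset U$ be a closed concentric disk and put
$\theta = \mu(U')/24 > 0$. The graphs over $U'$ of the zeros of
$\mathcal E$ form a compact set. It is null for $\mu \times \mu$,
because $\mu$ has no atoms. So there is a continuous function
$\chi \ge 0$ on $\PP^1(\CC)^2$ that equals $1$ on an open neighborhood
$\Omega$ of this set and satisfies
$\int \chi \, d(\mu \times \mu) \le \theta$.

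The maps $\gamma \in \mathcal N$ whose graph over $U'$ is not
contained in $\Omega$ form a compact set, on which $\mathcal E$ has a
positive lower bound. Let $\hh(X) < c_0$, let $k, l$ be as in
Lemma~\ref{lemma:branches}, and set $X' = (f^k, f^l)(X)$. If $c_0$ is
small enough, the maps $\eta \circ \psi$ provided by that lemma have
their graphs over $U'$ inside $\Omega$. Since
$\nu_{X'} = (\xi, \eta)_* \xi^* \mu/\deg \xi$, we get
\begin{equation}\label{eqn:large}
  \int \chi \, d\nu_{X'} \ge \frac{\mu(U')}{8} = 3 \theta.
\end{equation}
Moreover, \eqref{eqn:projection} gives
\begin{equation}\label{eqn:slope}
  \frac{\hh(X')}{a(X')} = \frac{d^l}{a(X)} \hh(X) < 2 d c_0.
\end{equation}

\textsc{Step 2}: Equidistribution. There exist $\varepsilon > 0$ and a
proper closed subset $Z_0 \subset \PP^1 \times \PP^1$ over $K$ such
that
\begin{equation}\label{eqn:small}
  \langle \chi \rangle_z \le 2 \theta \quad
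  \text{whenever } z \notin Z_0 \text{ and } \hh_f(z) \le \varepsilon.
\end{equation}
Indeed, otherwise there would be a generic sequence $(z_j)$ with
$\hh_f(z_j) \to 0$ and $\langle \chi \rangle_{z_j} > 2 \theta$. By
Theorem~\ref{thm:arakelov}.(iii.) its orbits would equidistribute to
$\mu \times \mu$, which is impossible. Note that $\varepsilon$ and
$Z_0$ do not depend on $X$. We may assume that
$4 d c_0 < \varepsilon$.

We claim that $X' \subseteq Z_0$. Suppose not. For $j \in \NN$, the
bundle $\MM_j = j x^* \LL_f + y^* \LL_f$ on $\widetilde{X'}$ satisfies
\[
  \frac{\MM_j^2}{\deg \mathcal M_j}
  = \frac{2 j \hh(X')}{j a(X') + b(X')} < \varepsilon
\]
by~\eqref{eqn:slope}. Theorem~\ref{thm:arakelov}.(ii.) provides
pairwise distinct smooth points $z_j = (x_j, y_j)$ of
$X' \setminus Z_0$ with $j \hh_f(x_j) + \hh_f(y_j) \le \varepsilon$.
In particular $\hh_f(x_j) \to 0$. Apply
Theorem~\ref{thm:arakelov}.(iii.) to $x^* \LL_f$ on $\widetilde{X'}$,
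at all places above $\infty$ of its field of definition. We find that
$\langle \chi \rangle_{z_j} \to \int \chi \, d\nu_{X'}$. This
contradicts~\eqref{eqn:large} and~\eqref{eqn:small}, and the claim
follows.

\textsc{Step 3}: Conclusion. Let $Z$ be the union of the nonfibral
irreducible curves in $Z_0$. There are finitely many of them, so we
can decrease $c_0$ until $2 d c_0$ is below every positive value of
$\hh/a$ on these curves. Then~\eqref{eqn:slope} forces $\hh(X') = 0$,
and hence $\hh(X) = 0$.
\end{proof}

\subsection{Curves of positive height}

We turn the gap into a count of small points. The passage to an image
of large height is borrowed from the toric case; see~\cite{DP99}.

\begin{prop}\label{prop:count}
Let $X$ be a reduced divisor over $K$ of degree $\delta \ge 1$ whose
components are nonfibral and have positive height. Then $X$ contains
$O(\delta^2 \log 2\delta)$ points $z$ with
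$\hh_f(z) \le c_0/(8 d \delta)$.
\end{prop}

\begin{proof}
We may assume that $X$ is irreducible over $K$. Then $\delta \ge 2$,
and $\hh(X) \ge c_0$ by Theorem~\ref{thm:gap}. We count points on the
normalization $\widetilde X$.

\textsc{Step 1}: Large height. Suppose that more than $4 d \delta^2$
points of $\widetilde X$ have height at most $\theta$. Take an
admissible $r \in [2\delta, 4d\delta]$, and let $W$ be the space of
forms of degree $r$ over $K$ that vanish on $X$. Then
\[
  \dim W = (r + 1 - a(X))(r + 1 - b(X)) \ge (r + 1)^2/2.
\]
The bundle $\mathcal O(r, r)$ has degree $r \delta \le 4 d \delta^2$
on $\widetilde X$. Our points are evenly distributed among the
geometric components, which are conjugate. So a form of degree $r$
over $\Kbar$ that vanishes at all of them vanishes on $X$. In other
words, $W \otimes \Kbar$ is cut out by the evaluations at these
points. By Lemma~\ref{lemma:basis} and Theorem~\ref{thm:siegel}, the
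space $W$ contains a nonzero $F = \sum u_e e$ with
$h(u) \le r \theta + O(\log 2r)$. Lemma~\ref{lemma:divisor} gives
\[
  \hh(X) \le \hh(\dv F) \le 4 d \delta \theta + C_1 \log 2\delta
\]
for a constant $C_1$. Consequently, if $\hh(X) > 2 C_1 \log 2\delta$,
then at most $4 d \delta^2$ points of $\widetilde X$ have height at
most $\hh(X)/(8 d \delta)$.

\textsc{Step 2}: The general case. Let $X_j = (f^j, f^j)(X)$ and
$\delta_j = \deg X_j$. Let $e_j$ be the degree of
$\widetilde X \to \widetilde X_j$, and put $\lambda_j = d^{2j}/e_j$.
By~\eqref{eqn:projection},
\[
  \hh(X_j) = \lambda_j \hh(X), \qquad
  \delta_j = d^{-j} \lambda_j \delta, \qquad
  e_j \delta_j^2 = \lambda_j \delta^2.
\]
We have $\lambda_0 = 1$ and $\lambda_{j + 1} \le d^2 \lambda_j$.
Moreover $\lambda_j \ge d^j/\delta$ tends to infinity. Given
$\Lambda \ge 1$, we can therefore find $j$ with
\[
  \Lambda \log 2\delta \le \lambda_j \le d^2 \Lambda \log 2\delta.
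\]
Then $\log 2\delta_j \le \lambda_j/\Lambda + \log \lambda_j$ and
$\lambda_j \ge \Lambda$. If $\Lambda$ is large in terms of $c_0$ and
$C_1$, we obtain
$\hh(X_j) \ge c_0 \lambda_j > 2 C_1 \log 2\delta_j$. So Step~1 applies
to $X_j$. A point of $\widetilde X$ of height at most
$c_0/(8 d \delta)$ is mapped to a point of height at most
\[
  \frac{d^j \hh(X)}{8 d \delta} = \frac{\hh(X_j)}{8 d \delta_j}.
\]
Hence there are at most
$4 d e_j \delta_j^2 = 4 d \lambda_j \delta^2 \ll \delta^2 \log 2\delta$
such points.
\end{proof}

\subsection{Curves of height zero}

Let $\p$ be a good place above $p$. The \textit{reduction}
$\overline E$ of an effective divisor $E$ is obtained by reducing a
primitive equation. It is additive in $E$ by Gauss's lemma. It
commutes with pullback by $(f^k, f^l)$, since $\p$ is good. Let
$\Delta$ be the diagonal, and let $\Gamma$ be the curve $y = x^p$ in
characteristic $p$.

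\begin{lemma}\label{lemma:prime}
There exist a prime $p$ that splits completely in $K$ and a good place
$\p$ above it with the following property. Let $X$ be a nonfibral
irreducible curve with $\hh(X) = 0$. Then
$\Gamma \not\subseteq \overline X$. If $X \neq \Delta$, then also
$\overline \Delta \not\subseteq \overline X$.
\end{lemma}

\begin{proof}
Call a divisor on $\PP^1 \times \PP^1$ \textit{separable} if it is
geometrically reduced and both projections are finite and separable on
each component. A product of two nonconstant separable maps of $\PP^1$
is \'etale outside finitely many fibers. So pullback by such a product
preserves separable divisors.

Let $Z$ be as in Theorem~\ref{thm:gap}. Let $Z'$ be the reduced union
of $Z$ with the curves $y = f^j(x)$ and $x = f^j(y)$, for all
$j \ge 0$ with $d^j \le \deg Z$. It is separable, and so is its
reduction at almost all places. Choose $p > d$ split completely in $K$
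and a good $\p$ above it such that $\overline{Z'}$ is separable. The
reduction of $f$ is separable as well, since $p > d$.

By Theorem~\ref{thm:gap}, there is $\Phi = (f^k, f^l)$ with
$\Phi(X) \subseteq Z$. So $X$ is a component of $\Phi^* Z'$, whose
reduction is separable. As the second projection is inseparable on
$\Gamma$, the first assertion follows.

Suppose that $X \neq \Delta$ and
$\overline \Delta \subseteq \overline X$. Then $\overline Z$ contains
$\overline \Phi(\overline \Delta)$, a curve of degree
$1 + d^{|k - l|}$. Thus $d^{|k - l|} \le \deg Z$, which means that
$\Phi(\Delta) \subseteq Z'$. Therefore $X + \Delta \le \Phi^* Z'$, and
the reduction of $\Phi^* Z'$ contains $\overline \Delta$ twice. This
contradicts its separability.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm:main}}

Fix $p$ and $\p$ as in Lemma~\ref{lemma:prime}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
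Fix $D \in \NN$ and $i \in \{1, 2\}$, and write $H = H_i$. It suffices
to bound the number of elements of~\eqref{eqn:set} that lie in $\Kbar$
and have type~$i$. Every upper bound on a height that we need below is
$\gg 1/(D^2 \log 2D)$. So all of them hold if $c$ is small enough in
terms of $K$ and $f$.

\textsc{Step 1}: The auxiliary forms. Let
$\mathcal W = \{1, 2, 4, \dots, 2^J\}$, where $4D \le 2^J < 8D$. For
each $w \in \mathcal W$, apply Proposition~\ref{prop:auxiliary} to $H$
with $n = 2$ and $R = p$. We obtain a form $F_w$ of degree
$r_w \ll w^2 \log 2w$. Note that $\sum_w r_w \ll D^2 \log 2D$.

Let $E$ be the reduced union of the nonfibral components of height
zero of the divisors $\dv F_w$, with $\Delta$ omitted if $i = 2$. It
is defined over $K$, so it has a primitive equation $P(\bx, \by)$ over
$\ZZ_p$. Define
\[
  Q(\bx) =
  \begin{cases}
    P(\bx, \bx^{(p)}) & \text{if } i = 1, \\
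    P(\bx, \bx)^{p - 1} & \text{if } i = 2.
  \end{cases}
\]
By Lemma~\ref{lemma:prime} the form $Q$ is primitive. Its degree is
$O(D^2 \log 2D)$. Apply Proposition~\ref{prop:auxiliary} to $Q$ with
$n = 1$ and $w = 2$. We obtain a nonzero binary form $F_0$ over $K$ of
degree $O((D \log 2D)^2)$.

We discard the zeros of $F_0$. We also discard all $\alpha$ such that
$\{\alpha\} \times \PP^1$ or $\PP^1 \times \{\alpha\}$ is a component
of some $\dv F_w$. The discarded set is stable under conjugation and
has $O((D \log 2D)^2)$ elements. Let $\mathcal S$ be any finite set of
the remaining points that is stable under conjugation. We have to show
that $|\mathcal S| \ll (D \log 2D)^3$. Put
\[
  \Sigma = \{ (\alpha, \beta) \colon \alpha \in \mathcal S, \
  \beta \in \Pi(\alpha) \} \setminus E.
\]
By Proposition~\ref{prop:congruence}.(i.), the set $\Sigma$ is stable
under conjugation, lies in $\mathcal S \times \mathcal S$, and has at
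most $D |\mathcal S|$ elements. We estimate the total proximity of
$\Sigma$ to $H$ in two ways.

\textsc{Step 2}: The lower bound. Let $\alpha \in \mathcal S$ be
represented by a primitive vector $\bx$. Let $\Pi_E$ be the set of
$\beta \in \Pi(\alpha)$ with $(\alpha, \beta) \in E$. The binary form
$P(\bx, \cdot)$ has integral coefficients and vanishes on $\Pi_E$. By
Gauss's lemma, it is the product of
$\prod_{\beta \in \Pi_E} (\by \wedge \by_\beta)$ and a form with
integral coefficients. Therefore
\[
  \|Q\|_\p(\alpha) \le \prod_{\beta \in \Pi_E} \|H\|_\p(\alpha, \beta),
  \quad \text{so} \quad
  \rho_Q(\alpha) \ge \min \Bigl\{ 1,
  \sum_{\beta \in \Pi_E} \rho_H(\alpha, \beta) \Bigr\}.
\]
Together with Proposition~\ref{prop:congruence}.(iii.), this gives
\[
  \sum_{\beta \in \Pi(\alpha) \setminus \Pi_E} \rho_H(\alpha, \beta)
  \ge 1 - \rho_Q(\alpha).
\]
Since $F_0(\alpha) \neq 0$, we have
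$\langle \rho_Q \rangle_\alpha < 1/2$. Summing over $\mathcal S$
yields
\begin{equation}\label{eqn:lower}
  \sum_{z \in \Sigma} \rho_H(z) \ge \frac{|\mathcal S|}{2}.
\end{equation}

\textsc{Step 3}: The upper bound. The left-hand side
of~\eqref{eqn:lower} equals
$\sum_{z \in \Sigma} \langle \rho_H \rangle_z$. The points with
$\langle \rho_H \rangle_z < 2^{-J}$ contribute at most
$|\Sigma|/(4D) \le |\mathcal S|/4$. Every other point lies in one of
the sets
\[
  \Sigma_w = \{ z \in \Sigma \colon
  1/w \le \langle \rho_H \rangle_z < 2/w \},
  \qquad w \in \mathcal W.
\]
Let $z \in \Sigma_w$. Then $F_w(z) = 0$. Both coordinates of $z$ are in
$\mathcal S$, so $z$ lies on no fibral component of $\dv F_w$. It does
not lie on $E$. If $i = 2$, it does not lie on $\Delta$ either, by
Proposition~\ref{prop:congruence}.(ii.). Hence $z$ lies on a nonfibral
component of positive height. The union of these components is defined
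over $K$ and has degree at most $2 r_w$. So
Proposition~\ref{prop:count} gives
\[
  |\Sigma_w| \ll r_w^2 \log 2 r_w \ll w^4 (\log 2w)^3.
\]
Comparing with~\eqref{eqn:lower}, we conclude that
\[
  \frac{|\mathcal S|}{4}
  \le \sum_{w \in \mathcal W} \frac{2}{w} |\Sigma_w|
  \ll \sum_{w \in \mathcal W} (w \log 2w)^3
  \ll (D \log 2D)^3. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transfer}]
For (i.), let $J \ge 0$ be minimal with
$d^J \hh_f(\alpha) > c/(D^2 \log 2D)$. Let $D_j$ be the degree of
$f^j(\alpha)$ over $\Kab$, so that $D_{j + 1}$ divides $D_j$. The
points $f^j(\alpha)$ have different heights, so no two of them are
conjugate. If $j < J$ and $D_j = D'$, then $f^j(\alpha)$ has at least
$D'$ conjugates, all in the set~\eqref{eqn:set} for $D'$. So each
value $D'$ is taken by $O(D'^2 (\log 2D')^3)$ indices $j < J$. Distinct
values differ by a factor of at least $2$. Hence
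$J \ll D^2 (\log 2D)^3$, which proves~(i.).

For (ii.), we may assume that $\alpha$ lies in~\eqref{eqn:set}. Then
so do all its conjugates, and $[K(\alpha) : K] \ll (D \log 2D)^3$. Now
apply the hypothesis. Part (iii.) follows from (ii.) and Mello's
theorem~\cite{Mel26}, quoted in the introduction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AP}]
The points in question have canonical height at most
$d^{-n} \hh_f(\alpha_0)$. For large $n$, apply Theorem~\ref{thm:main}
with $D = \lfloor d^{n/3}/n^2 \rfloor$.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm:house}}

Let $K'/K$ be a finite extension. Let
$P \in K'[t_1^{\pm 1}, \dots, t_s^{\pm 1}][T]$ be monic in $T$. For
$t \in \Gm^s(\Kbar)$ define
\[
  m_P(t) = \sum_{\beta \colon P(t, \beta) = 0} \hh_f(\beta),
\]
where roots are counted with multiplicity.

\begin{lemma}\label{lemma:limit}
There is a real number $m(P)$ such that $m_P(\zeta_j) \to m(P)$ for
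every generic sequence $(\zeta_j)$ of torsion points of $\Gm^s$. If
$P \notin K'[T]$, then $m(P) \ge c_0/2$.
\end{lemma}

\begin{proof}
For the first assertion we take places and conjugates over $K'$. We
have $m_P(\zeta) = \sum_v n_v \langle u_v \rangle_\zeta$, where
\[
  u_v(t) = \sum_{\beta \colon P(t, \beta) = 0} G_v(\beta, 1).
\]
For almost all $v$, the function $u_v$ vanishes on the locus
$|t_1|_v = \dots = |t_s|_v = 1$. For archimedean $v$ it is continuous.
For finite $v$ it is the uniform limit of the functions
$d^{-j} \sum_\beta \log |\bff^j(\beta, 1)|_v$. By Gauss's lemma, the
last sum is the logarithm of the largest absolute value of a
coefficient of
\[
  \prod_\beta \bigl( f_{j,0}(\beta, 1) T + f_{j,1}(\beta, 1) \bigr).
\]
These coefficients are Laurent polynomials in $t$ without a common
zero. So $u_v$ extends continuously to the Berkovich torus. Torsion
points lie in the compact locus above. Hence
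Theorem~\ref{thm:arakelov}.(iii.), applied to the Weil height on
$\PP^s$, shows that each $\langle u_v \rangle_{\zeta_j}$ has a limit
independent of the sequence. This proves the first assertion.

Suppose that $P \notin K'[T]$. For $e \in \ZZ^s$ outside finitely many
hyperplanes, $P(t^{e_1}, \dots, t^{e_s}, T)$ still depends on the
single variable $t$. As it is monic in $T$, the closure of its zero
set in $\PP^1 \times \PP^1$ has a nonfibral irreducible component $X$.
Write $a = a(X)$ and $b = b(X)$. By Theorem~\ref{thm:gap}.(i.), the
bundle $\MM_j = j x^* \LL_{T^d} + y^* \LL_f$ on $\widetilde X$
satisfies
\[
  \frac{\MM_j^2}{2 \deg \mathcal M_j}
  = \frac{j \hh_{T^d, f}(X)}{j a + b} > \frac{c_0}{2a}
\]
for large $j$. By Theorem~\ref{thm:arakelov}.(ii.), all but finitely
many points $(\zeta, \beta) \in X$ with $\zeta$ a root of unity satisfy
$\hh_f(\beta) \ge c_0/(2a)$. Above almost every $\zeta$ there are $a$
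distinct points of $X$ with $\beta \in \Kbar$. Therefore
$m_P(\zeta^{e_1}, \dots, \zeta^{e_s}) \ge c_0/2$ for almost all roots
of unity $\zeta$.

The union of the one-parameter subgroups that we have used is Zariski
dense. So the torsion points with $m_P \ge c_0/2$ are Zariski dense in
$\Gm^s$. They contain a generic sequence, whence $m(P) \ge c_0/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:house}]
Take $c = c_0/3$, and suppose that there are infinitely many
exceptions $\alpha_j$ for some $D$ and $B$. We may assume that their
minimal polynomials $A_j$ over $\Kcyc$ are pairwise distinct and have
the same degree. The coefficients of the $A_j$ are algebraic integers
of house at most $(1 + B)^D$. By Theorem~\ref{thm:loxton}, we can pass
to a subsequence along which $A_j(T) = P(\zeta_j, T)$. Here $P$ is a
fixed polynomial as above and the $\zeta_j$ are torsion points of
$\Gm^s$.

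Consider a minimal Zariski closed subset of $\Gm^s$ over $\Kbar$ that
contains infinitely many $\zeta_j$. It is irreducible, and these
$\zeta_j$ form a generic sequence in it. By Laurent's
theorem~\cite{Lau84}, an irreducible subvariety with dense torsion
points is a torsion translate of a subtorus. After parametrizing this
translate and enlarging $K'$, we may thus assume that $(\zeta_j)$ is
generic in $\Gm^s$. Since the $A_j$ are distinct, $P \notin K'[T]$.

All roots of $A_j$ are conjugate to $\alpha_j$. Hence
$m_P(\zeta_j) \le D \hh_f(\alpha_j) < c_0/3$, which contradicts
Lemma~\ref{lemma:limit}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SZ}]
Let $c$ be as in Theorem~\ref{thm:house}, and suppose that the maximum
is less than $c/D$. Then $\hh_f(\alpha) < c/D$. Since
$\hat\lambda_{\sigma(f)} - \log^+ |\cdot|$ is bounded, the house of
$\alpha$ is bounded in terms of $K$ and $f$. Finally,
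$[\Kcyc(\alpha) : \Kcyc] \le D$. So Theorem~\ref{thm:house} leaves
finitely many possibilities for~$\alpha$.
\end{proof}

\section{Final remarks}\label{sec:final}

Our results fall short of the relative Dynamical Lehmer Conjecture in
two respects.

First, we do not exclude wandering points from the
set~\eqref{eqn:set}. Doing so would give a lower bound of polynomial
decay over $K$ itself. To our knowledge this is open already for
$T^2 + T$. By Corollary~\ref{cor:transfer}.(ii.), that absolute
problem is the only remaining obstacle to a polynomial bound over
$\Kab$.

Second, the exponent in Theorem~\ref{thm:main} is $2$. The loss occurs
in Proposition~\ref{prop:auxiliary}, where detecting a proportion
$1/w$ of the conjugates takes a form of degree about $w^2$.
Theorem~\ref{thm:house} suggests that the following stronger statement
is true.

\begin{conj}
Let $f \in K(T)$ be nonexceptional. There exist $c, C, \kappa > 0$
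such that, for all $D \in \NN$, at most $C D^\kappa$ points of degree
at most $D$ over $\Kab$ have canonical height less than $c/D$.
\end{conj}

Finally, the constant $c_0$ of Theorem~\ref{thm:gap} comes from
compactness arguments. For this reason the constants in our theorems
are not explicit, although the exponents are.

\end{document}
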